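\documentclass{scrartcl}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\sech}{sech}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{The far field of steady and time-periodic plane viscous flow driven by a net force}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

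\begin{abstract}
We determine the far field of plane Navier--Stokes flows, steady or time-periodic, that are at rest at infinity and receive a net force from a body or from a localized forcing. By Stokes' paradox, no linear problem describes this far field. We consider mirror-symmetric flows whose vorticity has one sign on some half-circle around the source, and we assume no smallness and no rate of decay. We prove that the velocity is $O(|z|^{-1/3})$, that the vorticity is $O(|z|^{-1})$, and that the flow is asymptotic, in the mean over large annuli, to the steady Schlichting--Bickley jet with the same momentum. Such flows exist for every small symmetric steady force with nonzero resultant, and for a class of arbitrarily large forces. For these flows the result confirms the leading term predicted by Guillod and Wittwer.
\end{abstract}

\section{Introduction}

Let a viscous liquid fill the plane outside a body $\mathscr B$, which may be empty. The body is at rest, and so is the liquid at infinity. The motion is driven by a boundary velocity $u_*$ and a force $f$ of bounded support, both of period $\mathcal T$ in time. With unit viscosity, $z=(x,y)$, $\Omega=\R^2\setminus\mathscr B$ and $\T=\R/\mathcal T\mathbb Z$, the equations are
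\begin{equation}\label{NS}
\left\{\begin{aligned}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p&=f,\qquad \Div u=0&&\text{in }\T\times\Omega,\\
u&=u_*&&\text{on }\T\times\partial\Omega,\\
u(t,z)&\to0&&\text{as }|z|\to\infty.
\end{aligned}\right.
\end{equation}
Steady flows are a special case. We ask how $u$ and $\curl u$ behave for large $|z|$ when the mean force $F$ exerted on the liquid does not vanish.

For a body that translates, questions of this kind are well understood. In three dimensions, \textsc{Eiter} and \textsc{Galdi} \cite{EG} showed that the vorticity of a time-periodic flow concentrates in a parabolic wake, and that its oscillating part decays faster than its time average. Downstream expansions in the plane are due to \textsc{van Baalen} \cite{vB}. These results rest on the Oseen fundamental solution, which gives the leading term. The authors of \cite{EG} point out that a body at rest is a different problem. In the plane the difference is greatest. The Stokes flow produced by a net force grows logarithmically, so the nonlinearity must decide the leading term, however small the data are.

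Even for steady flows this is a long-standing problem; see \cite[Chapter XII]{Galdi}, the survey \cite{KR} and the recent overview in \cite{Wat}. A steady solution with finite Dirichlet integral has vorticity $o(|z|^{-3/4})$ and a uniform limit at infinity \cite{GW78,Amick,KPR}, but these results give no rate for the velocity if the limit is zero. Solutions that vanish at infinity have been constructed under several symmetries \cite{Yam,PR}, and near flows with large circulation \cite{HW}; see also \cite{DI}. None of them carries a net force. For $F\neq0$, \textsc{Guillod} and \textsc{Wittwer} \cite{GuW} derived a formal expansion and supported it by numerical simulations. It predicts that the velocity decays like $|z|^{-1/3}$ in a region of width $|z|^{2/3}$. The leading term is the jet that \textsc{Schlichting} \cite{Sch} and \textsc{Bickley} \cite{Bi} found as a solution of Prandtl's equations:
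\begin{equation}\label{jet}
U_F(z)=6\alpha^2x^{-1/3}\sech^2\big(\alpha yx^{-2/3}\big)\,e_1\quad(x>0),\qquad U_F(z)=0\quad(x\le0),\qquad 48\alpha^3=F.
\end{equation}
As far as we know, no solution of \eqref{NS} had been shown to behave in this way.

We prove that \eqref{jet} is the far field of \emph{every} mirror-symmetric solution with finite Dirichlet integral and zero flux whose vorticity is nonnegative on one upper half-circle around the source; see Theorem \ref{main}. The solution may be large and time-periodic, and it is not assumed to be close to the jet. Theorem \ref{exist} shows that such solutions exist for all small symmetric steady forces with $F>0$, and for large forces whose curl is nonnegative in the upper half-plane. For these forces Stokes' paradox is thus resolved by the formation of a jet, and Prandtl's theory holds at infinity for the full equations.

As in \cite{EG}, we split $u$ into its time average and a purely periodic part, and we treat the latter with a time-periodic fundamental solution. The average needs other tools, because the local Reynolds number of the jet tends to infinity. There are three.
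\begin{enumerate}
\item Testing the vorticity equation with a polar angle produces a quadratic form with a nonnegative kernel. This gives an a priori bound with the scaling of the momentum flux. The symmetrization involved goes back to \textsc{Delort} \cite{Del}, and it was combined with mirror symmetry and a sign condition in \cite{LNX}.
\item Comparing level curves of the vorticity with streamlines shows that vorticity cannot reach high values of the stream function. This quantitative form of the Prandtl--Batchelor principle \cite{Bat} yields the sharp pointwise decay. The use of level curves of the vorticity and of the Bernoulli function follows \textsc{Amick} \cite{Amick}.
\item An identity with a completed square forces the flow to be nearly parallel. It was suggested by the combination of Pohozaev and isoperimetric inequalities in \cite{Lions,GPSY}.
\end{enumerate}
In von Mises variables, every scaling limit of the flow then solves the porous medium equation with a point source, and the positive kernel identifies its mass.

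Section \ref{s:not} fixes the notation and Section \ref{s:main} states the results. The equations for the time average are derived in Section \ref{s:mean}. Sections \ref{s:form}, \ref{s:point} and \ref{s:align} develop the three tools in turn, and Section \ref{s:end} completes the proofs.

\section{Notation}\label{s:not}

We write $z^*=(x,-y)$, $a^\perp=(a_2,-a_1)$ and $\curl u=\partial_xu_2-\partial_yu_1$. The upper half-plane is $\HH$, and its boundary is called the axis. The sets
\[
B_r=\{|z|<r\},\qquad S_r=\{|z|=r\},\qquad A_r=\{r<|z|<2r\},\qquad A_r'=\{r/2<|z|<4r\}
\]
are always intersected with $\HH$, while $D(z,\ell)$ is a full disk. Spatial integrals without a stated domain are taken over $\HH$. The time average is $\cP$, and $\cP_\perp=I-\cP$. We write $a\lesssim b$ for $a\le Cb$, where $C$ may depend on the solution under consideration.

The Green function of $\HH$ is
\[
G(z,z')=\frac1{4\pi}\log\Big(1+\frac{4yy'}{|z-z'|^2}\Big),\qquad |\nabla_zG|\le\frac{y'}{\pi|z-z'|\,|z^*-z'|},
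\]
and $G\mu$ is the potential of $\mu$. We use two standard estimates. The first is
\begin{equation}\label{grad}
|\nabla\phi(z)|\lesssim \ell^{-1}\sup_{D(z,\ell)}|\phi|+\ell\sup_{D(z,\ell)}|\Delta\phi|,
\end{equation}
where the first supremum may be replaced by $\phi(z)$ if $\phi\ge0$. The second is Stampacchia's bound. If $\Div b=0$, if $-\Delta\phi+b\cdot\nabla\phi\le g_0+\Div g_1$ in a domain of diameter at most $R$, and if $\phi\le0$ on its boundary, then
\begin{equation}\label{stamp}
\phi\le C\big(R^2\|g_0\|_\infty+R\|g_1\|_\infty\big)
\end{equation}
with an absolute constant $C$.

\section{Main results}\label{s:main}

Only the equations near infinity matter for the first theorem.

\begin{defn}\label{def}
A \emph{symmetric decaying flow} is a smooth solution $(u,p)$ of the equations in the first line of \eqref{NS}, with $f=0$, on $\T\times\{|z|\ge R_0\}$ for some $R_0>0$, such that
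\begin{enumerate}
\item[i.] $u_1$ and $p$ are even in $y$, and $u_2$ is odd in $y$;
\item[ii.] the flux of $u(t,\cdot)$ through $\{|z|=R_0\}$ is zero for all $t$;
\item[iii.] $\nabla u\in L^2(\T\times\{|z|>R_0\})$, and $u\to0$ as $|z|\to\infty$, uniformly in $t$.
\end{enumerate}
Its \emph{net force} is the number
\[
F=\int_{|z|=R}\cP\big(u_1u+pe_1-\nabla u_1\big)\cdot\frac z{|z|}\,d\ell ,
\]
which does not depend on $R\ge R_0$.
\end{defn}

\begin{thm}\label{main}
Let $u$ be a symmetric decaying flow with
\begin{equation}\label{sign}
\curl u\ge0\quad\text{on }\T\times S_{R_0}.
\end{equation}
Then $F\ge0$, and for all $t\in\T$ and $|z|\ge R_0$,
\begin{align}
|u|&\le C|z|^{-1/3},&|\curl u|&\le C|z|^{-1},\label{decay}\\
|\cP_\perp u|&\le C|z|^{-2},&|\nabla\cP_\perp u|&\le C|z|^{-3}.\label{decayperp}
\end{align}
Moreover, as $r\to\infty$ and uniformly in $t$,
\begin{align}
\|u(t)-U_F\|_{L^q(A_r)}&=o\big(r^{\frac5{3q}-\frac13}\big)&&(2<q<\infty),\label{asu}\\
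\|\curl u(t)-\curl U_F\|_{L^q(A_r)}&=o\big(r^{\frac5{3q}-1}\big)&&(1\le q<\infty).\label{asw}
\end{align}
\end{thm}

\begin{thm}\label{exist}
Let $f\in C_0^\infty(\R^2)^2$ be independent of time, with $f_1$ even and $f_2$ odd in $y$, and let $\int_{\R^2}f_1>0$. Then \eqref{NS} with $\Omega=\R^2$ and force $\sigma f$ has a steady solution that satisfies the hypotheses of Theorem \ref{main}, with $F=\sigma\int_{\R^2}f_1$, in each of the following cases:
\begin{enumerate}
\item[a.] $\curl f\ge0$ in $\HH$, and $\sigma>0$ is arbitrary;
\item[b.] $0<\sigma\le\sigma_0$, where $\sigma_0>0$ depends on $f$.
\end{enumerate}
\end{thm}

\begin{rem}
If $F>0$, the powers of $r$ in \eqref{asu} and \eqref{asw} are the orders of the corresponding norms of $U_F$ and $\curl U_F$. The proof shows convergence in measure in the similarity variables of the jet, so both exponents in \eqref{decay} are optimal. Neither the shape of the body nor the period enters the leading term.
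\end{rem}

\begin{rem}
Condition \eqref{sign} is the sign of the vorticity of a Stokeslet. The opposite sign is reduced to it by the reflection $x\mapsto-x$. If $\Omega=\R^2$ and $\curl f\ge0$ in $\T\times\HH$, the maximum principle gives \eqref{sign} for every symmetric decaying solution.
\end{rem}

\begin{rem}
The prediction of \cite{GuW} is not settled in full. We do not treat flows without symmetry or without \eqref{sign}. We prove neither $q=\infty$ in \eqref{asu} nor the predicted rate $|z|^{-2/3}$ outside the jet. Existence is shown only for steady forces in the whole plane.
\end{rem}

\section{The time-averaged flow}\label{s:mean}

Until the proof of Theorem \ref{exist}, $u$ is as in Theorem \ref{main}. By interior regularity \cite{Serrin}, all spatial derivatives of $u$ are bounded near infinity. By interpolation they tend to zero there. The maximum principle for the vorticity equation then gives $\curl u\ge0$ in $\T\times(\HH\setminus B_{R_0})$.

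By i.\ and ii., $u$ has a stream function that is odd in $y$. We multiply it and the pressure by a radial cut-off function and enlarge $R_0$. We may thus assume that $u$ is a smooth symmetric solution in $\T\times\R^2$, with a force $f$ supported in $\{|z|<R_0\}$, and that $F=\int_{\R^2}\cP f_1$. Put
\[
v=\cP u=(\psi_y,-\psi_x),\qquad w=\cP_\perp u,\qquad \omega=\curl v=-\Delta\psi ,
\]
with $\psi$ odd in $y$. The negative part $\omega_-$ of $\omega$ in $\HH$ is supported in $\overline{B_{R_0}}$. The function $\psi+G\omega_-$ is superharmonic in $\HH$, vanishes on the axis and is $o(|z|)$. The Phragm\'en--Lindel\"of principle and the Riesz decomposition give
\begin{equation}\label{riesz}
\psi=G\omega,\qquad \Sigma:=\int\frac{y|\omega|}{1+|z|^2}<\infty .
\end{equation}
We fix $C_0$ such that $\psi^\sharp:=\psi+C_0\ge1+G\omega_+$.

\begin{lem}\label{osc}
We have $|w|+|\nabla w|\lesssim|z|^{-2}$. If $|\omega|\lesssim|z|^{-a}$ with $0\le a\le1$, then $|\nabla w|\lesssim|z|^{-2-a}$.
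\end{lem}

\begin{proof}
Let $\Gamma_\perp$ be the purely periodic part of the time-periodic Stokes fundamental solution in the plane. By \cite{EK}, $\Gamma_\perp$ is locally integrable, $\nabla\Gamma_\perp\in L^1(\T\times\R^2)$, and $\|\nabla^j\Gamma_\perp(\cdot,z)\|_{L^1(\T)}\lesssim|z|^{-2-j}$ for $|z|\ge1$. We have
\[
w=\Gamma_\perp*f-\nabla\Gamma_\perp*(u\otimes w+w\otimes v),\qquad
\nabla w=\nabla\Gamma_\perp*\big(f+(\curl w)u^\perp+\omega w^\perp\big).
\]
Indeed, in the first formula each time harmonic of the difference of the two sides is a decaying solution of a homogeneous Stokes resolvent problem, hence zero. The second formula follows because $\Gamma_\perp$ annihilates gradients.

Let $h(r)$ be the supremum of $|w|$ over $|z|\ge r$. Since $u\to0$, the first formula gives
\[
h(2r)\le o(1)\,h(r)+Cr^{-3}\int_0^rh(s)s\,ds+Cr^{-2}.
\]
This yields first $h\lesssim r^{-1}$ and then $h\lesssim r^{-2}$. For $\nabla w$ the second formula gives the same inequality, with $h(s)+(1+s)^{-2-a}$ under the integral and $r^{-2-a}$ as the last term. It yields successively the rates $1$, $2$, $\min\{2+a,5/2\}$ and $2+a$.
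\end{proof}

We introduce the mean flux of vorticity $J$ and the mean Bernoulli function $\Phi$:
\[
J=\omega v+V,\qquad V=E-\nabla\omega,\qquad E=\cP[(\curl u)w],\qquad \Phi=\cP\big(p+\tfrac12|u|^2\big).
\]
Averaging \eqref{NS} gives
\begin{equation}\label{bern}
\Div J=\curl\cP f,\qquad \nabla\Phi=J^\perp+\cP f=-\omega\nabla\psi+V^\perp+\cP f .
\end{equation}
We have $E=\cP[(\curl w)w]$, so $|E|\lesssim|z|^{-4}$. Outside $B_{R_0}$ the sign of $\curl u$ also gives $|E|\lesssim|z|^{-2}\omega$. On the axis, for $|x|\ge R_0$, we have $J=(0,-\omega_y)$ with $\omega_y\ge0$. Hence $\Phi(\cdot,0)$ is nonincreasing on both rays.

The maximum principle for $\curl u$ implies an approximate one for $\omega$. For a bounded open set $\cK\subset\HH\setminus B_{R_0}$,
\begin{equation}\label{mp}
\min_{\partial\cK}\omega-2\sup_{\T\times\cK}|\curl w|\le\omega\le\max_{\partial\cK}\omega+2\sup_{\T\times\cK}|\curl w|\quad\text{in }\cK .
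\end{equation}
In the same way, $\mathsf m(r):=\sup_{\HH\setminus B_r}\omega\le\max_{S_r}\omega+Cr^{-2}$.

\begin{lem}\label{cacc}
Let $r\ge2R_0$, and let $|v|\le n$ on $A_r'$, where $n\ge1/r$. Then
\begin{gather}
\int_{A_r}\big(|\nabla\omega|^2+|V|^2\big)\lesssim\frac nr\int_{A_r'}\omega^2,\label{c1}\\
\mathsf m(2r)\lesssim r^{-1}\big(n\,\mathsf m(r/2)\big)^{1/3}\Big(\int_{A_r'}\omega\Big)^{2/3}+r^{-2}.\label{c2}
\end{gather}
Moreover, $\nabla\omega\in L^2$, $|\omega|\lesssim|z|^{-3/4}$ and $|\nabla w|\lesssim|z|^{-11/4}$.
\end{lem}

\begin{proof}
Testing $\Div J=0$ with $\eta^2\omega$, where $\eta$ is a cut-off function, gives \eqref{c1}. Since $\omega$ vanishes at the ends of each half-circle, we have for $a>1$
\[
r\big(\mathsf m(2r)-Cr^{-2}\big)_+^a\le a\int_{A_r}\omega^{a-1}|\nabla\omega| .
\]
The choice $a=3/2$ gives \eqref{c2}. The choice $a=2$, with $\omega\in L^2$, gives $\mathsf m(r)\lesssim r^{-3/4}$, as in \cite{GW78}. Lemma \ref{osc} gives the last bound.
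\end{proof}

\section{A positive quadratic form}\label{s:form}

Put
\[
k(z,z')=\frac{yy'}{2\pi|z-z'|^2|z^*-z'|^2}.
\]
Let $z_0=(x_0,0)$, $\rho=|z-z_0|$ and $\rho'=|z'-z_0|$. A direct computation gives $(z-z_0)\cdot\nabla_zG=-2k\,(\rho^2-\rho'^2)$, which is antisymmetric in $(z,z')$. Writing $\omega'=\omega(z')$, we obtain
\begin{equation}\label{form}
\int\omega\,m(\rho)\,(z-z_0)\cdot\nabla\psi=\iint k\,(\rho^2-\rho'^2)\big(m(\rho')-m(\rho)\big)\,\omega\omega'
\end{equation}
whenever the integral on the left converges absolutely after inserting \eqref{riesz}. The kernel on the right is nonnegative if $m$ is nonincreasing. For a set $B\subset\HH$ let
\[
\mathcal I(B)=\iint_{B\times B}(x-x')^2k\,\omega_+\omega_+' .
\]

\begin{lem}\label{pos}
For $r\ge2R_0$ we have $\mathcal I(B_r)\lesssim r$ and $\int_{B_r}y\omega_+\lesssim r^{3/2}$.
\end{lem}

\begin{proof}
Let $x_0\in\{-2r,-3r\}$, and let $\theta\in[0,\pi]$ be the polar angle about $z_0$. Let $\eta=\eta(\rho/R)$ be a nonincreasing cut-off function, with $R\gg r$. We test $\Div J=\curl\cP f$ with $\theta\eta$. On the axis, $\theta$ is nonzero only for $x<x_0$, and there $J_2\le0$. On the support of $f$ we have $\theta=O(1/r)$. Hence
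\[
-\int J\cdot\nabla(\theta\eta)\le C/r .
\]
The terms containing $\nabla\eta$ vanish as $R\to\infty$, because $v$ is bounded and $\omega,\nabla\omega\in L^2$. So does $\int\eta\nabla\omega\cdot\nabla\theta$, because $\theta$ is harmonic. The term containing $E$ is $O(1/r)$. What remains is the left side of \eqref{form} with $m=\eta\rho^{-2}$.

For $z'\in B_{R_0}$ the kernel in \eqref{form} is at most $Cyy'|z^*-z'|^{-2}(\rho^{-2}+r^{-2})$. Hardy's inequality gives $\int_{\rho<r}|\omega|/y\lesssim r\|\nabla\omega\|_2$. So the terms containing $\omega_-$ are bounded by $Cr^{-1}\|\omega_-\|_1(\Sigma+\|\nabla\omega\|_2)$, and Fatou's lemma yields
\begin{equation}\label{posest}
\iint k\,\frac{(\rho^2-\rho'^2)^2}{\rho^2\rho'^2}\,\omega_+\omega_+'\le\frac Cr+\frac Cr\|\omega_-\|_1\big(\Sigma+\|\nabla\omega\|_2\big).
\end{equation}
Now $\rho^2-\rho'^2=(x-x')(x+x'-2x_0)+y^2-y'^2$. For $z,z'\in B_r$, the sum of the squares of this expression over the two values of $x_0$ is at least a constant times
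\[
r^2(x-x')^2+(y^2-y'^2)^2\gtrsim|z-z'|^2|z^*-z'|^2 .
\]
Both claims follow.
\end{proof}

We need a local consequence. Let $B$ be the part in $\HH$ of a disk or square of diameter comparable to $L$, with center at height $y_0\ge0$. Suppose that $0\le\omega\le W$ in $B$, and let $\mu_B=\int_By\omega/(y_0+L)$. The projection of this measure onto the $x$-axis has density at most $CWL$. Its variance is therefore at least a constant times $(\mu_B/WL)^2$. Since $k\gtrsim yy'L^{-2}(y_0+L)^{-2}$ on $B\times B$, we get
\begin{equation}\label{loc}
(\mu_B/L)^4\lesssim W^2\,\mathcal I(B).
\end{equation}

\begin{lem}\label{first}
We have $\int|\nabla_zG(z,z')|\,|\omega'|\,dz'\lesssim(1+|z|)^{-1/9}$. In particular, $|v|\lesssim(1+|z|)^{-1/9}$ and $|\psi|\lesssim|z|^{8/9}$.
\end{lem}

\begin{proof}
Let $r=|z|$ be large. By Lemma \ref{pos}, the region $|z-z'|\ge r/2$ contributes $O(r^{-1/2})$. The region $|z-z'|\le1$ contributes $O(r^{-3/4})$. Each of the remaining $O(\log r)$ dyadic shells contributes at most $C\mu_B/L$, where $B=D(z,L)\cap\HH$. By \eqref{loc} with $W=Cr^{-3/4}$, this is $O(r^{-1/8})$.
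\end{proof}

\section{Pointwise estimates}\label{s:point}

Let $\tau\in(0,1]$. By Lemma \ref{first} there is a smallest $A\ge1$ such that
\[
|v(z)|\le N(|z|)\quad\text{for all }z\ne0,\qquad N(r):=A\max\{r^{-1/3},\tau r^{-1/9}\}.
\]
We shall bound $A$ independently of $\tau$. \emph{In this section all constants are independent of $A$ and $\tau$.} A viscous jet of speed $N$ and length $r$ has flux, width and vorticity
\[
Q=\sqrt{rN},\qquad \delta=Q/N,\qquad W=N/\delta .
\]
The functions $Q$ and $\delta$ are increasing, and $W\ge1/r$, $\delta\le r^{2/3}$ and $N^2\delta\ge A^{3/2}$. Put
\[
\cW(c)=W(Q^{-1}(c)),\qquad \cQ(y)=Q(\delta^{-1}(y)).
\]
Then $\cW(c)\ge c^{-3}$, and $\cW$ is piecewise a power with exponents $-3$ and $-3/2$. The function $\cQ$ is the maximum of two powers with exponents $1/2$ and $4/5$, and $\cW(\cQ(y))=\cQ(y)/y^2$.

\begin{lem}\label{basic}
For $r\ge2R_0$ and $c>0$, with $N,Q,W$ evaluated at $r$,
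\[
\int_{B_r}|\omega|\lesssim Q^2,\quad \mathsf m(r)\lesssim W,\quad \int_{A_r}|V|^2\lesssim W^2Q,\quad \int_{B_r\cap\{c<\psi<8c\}}|v|^2\lesssim cQ^2 .
\]
There is $r'\in(r,2r)$ with $\osc_{S_{r'}}\Phi\lesssim N^2=WQ$.
\end{lem}

\begin{proof}
The first bound is Stokes' theorem. With it, \eqref{c2} becomes $\mathsf m(2r)/W\lesssim(\mathsf m(r/2)/W)^{1/3}+1$, and induction gives the second. The third follows from \eqref{c1}. For the fourth, test $-\Delta\psi=\omega$ in $B_r$ with $\min\{(\psi-c)_+,7c\}$. Finally, $\int_{A_r}|\nabla\Phi|\lesssim NQ^2+rW\sqrt Q\lesssim rN^2$.
\end{proof}

The next lemma is the main step. It says that vorticity is small wherever the stream function is large.

\begin{lem}\label{tail}
We have $\omega\lesssim\cW(\psi)$ in $\HH\cap\{\psi>0\}$.
\end{lem}

\begin{proof}
Fix $c_0\ge C_0$ with $\psi<c_0$ on $B_{2R_0}$. For $c\ge c_0$, the components of $\{\psi>c\}$ in $\HH$ are simply connected, by the minimum principle. They lie in $\{|z|\gtrsim c^{9/8}\}$ by Lemma \ref{first}. Hence, by Lemma \ref{cacc},
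\begin{equation}\label{small}
|\curl w|\lesssim c^{-3}\ \text{ on }\{\psi>c\},\qquad\int_{\{\psi>c\}}|E|^2\lesssim c^{-6}.
\end{equation}
Let $\mathcal O(c)$ be the supremum of $\osc_\cK\omega$ over these components $\cK$.

\emph{Step 1.} Let $R\ge4R_0$ satisfy $Q(R)\le c$, and evaluate $N,Q,W$ at $R$. Note that $W\ge c^{-3}$. We claim that
\begin{equation}\label{iter}
\mathcal O(8c)\lesssim\Theta:=\frac Qc\,\mathcal O(c)+W .
\end{equation}
Let $\cK_0\supset\cK_3$ be components of $\{\psi>c\}$ and $\{\psi>8c\}$. Test $\Div J=0$ in $\cK_0$ with $(\omega-s_0)h(\psi)^2\eta^2$. Here $h$ rises from $0$ to $1$ on $[c,2c]$, and $\eta$ equals $1$ on $B_{2R}$ and $0$ outside $B_{4R}$. We take $s_0=\inf_{\cK_0}\omega$ if $\cK_0\subset B_{2R}$, and $s_0=0$ otherwise. In both cases $|\omega-s_0|\lesssim\mathcal O(c)+W$ on $\cK_0$. Since $v\cdot\nabla\psi=0$, the transport term involves only $\nabla\eta$. Lemma \ref{basic} and \eqref{small} give
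\begin{equation}\label{Z}
\int_{\cK_0\cap\{\psi>2c\}\cap B_{2R}}\big(|\nabla\omega|^2+|V|^2\big)\lesssim(\mathcal O(c)+W)^2\frac{Q^2}c+W^2Q\lesssim c\,\Theta^2 .
\end{equation}

By the coarea formula there are regular values $c_1\in(2c,3c)$ and $c_2\in(7c,8c)$ of $\psi$ with
\[
\int_{\{\psi=c_i\}\cap\cK_0\cap B_{2R}}|V|\,d\ell\lesssim c^{-1}(c\,\Theta^2)^{1/2}(cQ^2)^{1/2}\le c\,\Theta .
\]
Let $\cK_i\supset\cK_3$ be the component of $\{\psi>c_i\}$, for $i=1,2$. Choose $R'\in(R,2R)$ with $\osc_{S_{R'}}\Phi\lesssim WQ$. Either $\partial\cK_i$ is a single closed curve in $B_{R'}$, or each component of $\partial\cK_i\cap B_{R'}$ reaches $S_{R'}$. In both cases \eqref{bern} shows that there are constants $\Phi_i$ with
\begin{equation}\label{const}
|\Phi-\Phi_i|\lesssim c\,\Theta\quad\text{on }\partial\cK_i\cap B_{R'}.
\end{equation}

Let $a=\max\{\inf_{\cK_3}\omega,\mathsf m(R)\}$ and $d=\sup_{\cK_3}\omega-a$. It suffices to prove $d\lesssim\Theta$, so we may assume that $d$ exceeds a large multiple of $W$. By \eqref{Z} there are regular values $s_1\in a+(\frac d5,\frac{2d}5)$ and $s_2\in a+(\frac{3d}5,\frac{4d}5)$ of $\omega$ with
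\[
\int_{\{\omega=s_j\}\cap\cK_1\cap B_{2R}}|V|\,d\ell\lesssim c\,\Theta^2/d .
\]
The set $\{\omega=s_j\}$ consists of closed curves in $B_R$. One of them separates a point of $\cK_3$ where $\omega>s_j+d/10$ from a point of $\cK_3$ where $\omega<s_j-d/10$. This curve meets $\cK_3$. By \eqref{mp} and \eqref{small} it is not contained in the simply connected set $\cK_1$. So it contains an arc in $\overline{\cK_1}$ from $\partial\cK_2$ to $\partial\cK_1$. Integrating \eqref{bern} along this arc and using \eqref{const}, we find
\[
\big|s_j(c_2-c_1)-(\Phi_1-\Phi_2)\big|\lesssim c\,\Theta+c\,\Theta^2/d\qquad(j=1,2).
\]
Subtraction gives $d\lesssim\Theta+\Theta^2/d$, which proves \eqref{iter}.

\emph{Step 2.} Choose $R$ with $Q(R)=\eps c$, where $\eps$ is small and fixed. Then \eqref{iter} gives $\mathcal O(8c)\le8^{-4}\mathcal O(c)+C\cW(c)$ for $c\ge c_*:=\max\{c_0,Q(4R_0)/\eps\}$. For $c\le8c_*$ we have $\cW(c)\gtrsim1\gtrsim\mathcal O(c)$. By induction, $\mathcal O(c)\le C_1\cW(c)$ for all $c\ge c_0$.

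\emph{Step 3.} It remains to exclude eddies with large, nearly constant vorticity. Let $\Lambda\ge8$ and $c\ge c_0$. Suppose that at some point $\psi=\Lambda c$ and $\omega=2\omega_0>2C_1\cW(c)$. On the component $\cK$ of $\{\psi>c\}$ containing this point we have $\omega_0\le\omega\le3\omega_0$, so $\cK$ is bounded. Let $\psi$ attain its maximum $m\ge\Lambda c$ over $\cK$ at $z_1$, and put $\ell=\sqrt{m/\omega_0}$.

The function $(\psi-c)1_\cK$ has Laplacian at least $-3\omega_0$ in $\R^2$. Its mean over $D(z_1,\ell)$ is therefore at least $m-c-\frac38m\ge\frac m2$. So $\cK$ covers half of this disk, and $\cK\cap D(z_1,\ell)\cap\{y>\ell/4\}$ has area at least $\ell^2$. It follows that $G\omega_+\gtrsim m$ on the convex set $D(z_1,6\ell)\cap\{y>\ell/4\}$. If $\Lambda$ is a large absolute constant, then $\psi>c$ on this set, which thus lies in $\cK$. It contains a disk of radius $2\ell$. At the center of that disk, $\psi\ge c+\omega_0\ell^2>m$, a contradiction.

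Hence $\omega\le2C_1\cW(\psi/\Lambda)$ where $\psi\ge\Lambda c_0$. Elsewhere the claim follows from the boundedness of $\omega$.
\end{proof}

\begin{lem}\label{height}
In $\HH$ we have $\psi\lesssim\cQ(y)$. Where $\psi$ exceeds a fixed constant, $|v|\lesssim N(Q^{-1}(\psi))$.
\end{lem}

\begin{proof}
Let $\tilde\cQ$ be the sum of the two powers whose maximum is $\cQ$. Then $-\tilde\cQ''$ is comparable to $\cW(\cQ)$. By Lemma \ref{tail}, for large $C$ the function $\psi-C\tilde\cQ(y)$ is subharmonic where it is positive. The Phragm\'en--Lindel\"of principle gives the first claim.

Let $c=\psi(z)$ be large and let $\ell=\eps\,\delta(Q^{-1}(c))$, so that $\ell^2\cW(c)=\eps^2c$. For small $\eps$ the first claim gives $y\ge6\ell$. Since $\Delta(\psi-c/2)_+\ge-C\cW(c)$, the mean of $\psi^\sharp$ over $D(z,\ell)$ is at least $c/4$. As $\psi^\sharp$ is positive and superharmonic in $D(z,3\ell)$, we get $\psi\gtrsim c$ in $D(z,\ell)$. Hence $0\le\omega\lesssim\cW(c)$ there, and \eqref{grad} gives $|v(z)|\lesssim c/\ell$.
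\end{proof}

A \emph{box of size $L$} is a rectangle $\Pi=\{|x-x_0|<L,\ L<y<4L\}$ with $L\ge2R_0$. Since $G\gtrsim1$ on $\Pi\times\Pi$, and since $\psi^\sharp$ is positive and superharmonic near $\Pi$,
\begin{equation}\label{box}
\int_\Pi\omega\lesssim\inf_\Pi\psi^\sharp,\qquad\int_\Pi|v|^2(\psi^\sharp)^{-2}\lesssim1 .
\end{equation}

\begin{prop}\label{point}
The bounds \eqref{decay} and \eqref{decayperp} hold. In addition, for large $r$ and $c$,
\begin{gather}
\psi\lesssim\sqrt y,\qquad |v|\lesssim1/\psi^\sharp,\qquad |E|\lesssim|z|^{-5},\label{p1}\\
\int_{A_r}\omega\lesssim r^{2/3},\qquad\int_{A_r}|V|^2\lesssim r^{-5/3},\qquad\int_{\{\psi>c\}}|V|^2\lesssim c^{-5}.\label{p2}
\end{gather}
\end{prop}

\begin{proof}
Let $K$ be large, let $r$ be large depending on $K$, and put $L=K\delta(r)$. We first show that
\begin{equation}\label{circ}
\frac1{rN}\int_{A_r'}\omega\lesssim K^{-1/5}+K^3A^{-3/8}.
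\end{equation}
The region $y<\delta/K$ contributes $O(1/K)$. The region $y>L$ is covered by $O(r/L')$ boxes of each dyadic size $L'\gtrsim L$. By \eqref{box} and Lemma \ref{height}, it contributes at most $CN^{-1}\sum_{L'}\cQ(L')/L'\lesssim K^{-1/5}$. Cover the rest by $O(r/L)$ disjoint squares $B_j$ of side $L$ resting on the axis. By \eqref{loc}, H\"older's inequality and Lemma \ref{pos},
\[
\sum_j\int_{B_j\cap\{y>\delta/K\}}\omega\lesssim K^2\sum_j\mu_{B_j}\lesssim K^2r\,(W^2L)^{1/4}=K^{9/4}rN\,(N^2\delta)^{-1/4}.
\]
This proves \eqref{circ}. By \eqref{c2} we conclude that, for every $\eps>0$, we have $\omega\le\eps W(|z|)$ as soon as $|z|$ and $A$ exceed a constant depending on $\eps$.

Now let $|z|=r$ be large, and let $K$ again be a free parameter. If $y\le K\delta$, then \eqref{grad} in $D(z,K\delta)$ and Lemma \ref{height} give $|v(z)|\lesssim(K^{-1/5}+K\eps)N$. If $y>K\delta$ and $\psi(z)\le\sqrt K\,Q$, then \eqref{grad} for $\psi^\sharp$ gives $|v(z)|\lesssim(K^{-1/2}+K\eps)N$. If $\psi(z)>\sqrt K\,Q$, then Lemma \ref{height} gives $|v(z)|\lesssim K^{-1/8}N$. We fix $K$ large and then $\eps$ small. If $A$ is large enough, it follows that $|v|\le N/2$ outside a fixed disk, and also inside it because $v$ is bounded. This contradicts the minimality of $A$.

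So $A$ is bounded independently of $\tau$. Letting $\tau\to0$, we get $|v|\lesssim|z|^{-1/3}$. Lemmas \ref{osc} and \ref{basic}--\ref{height} now give all claims but the last. For the last, repeat the proof of \eqref{Z} on all of $\{\psi>c/2\}$, with $s_0=0$, $R=c^3$ and $\omega\lesssim c^{-3}$, and use the second bound in \eqref{p2} outside $B_R$.
\end{proof}

\section{Alignment and concentration}\label{s:align}

From now on $r$ is large and $\delta=r^{2/3}$. We define a regularized vorticity and the velocity with which it is transported:
\[
\tilde\omega=\omega+|z|^{-10},\qquad\tilde v=J/\tilde\omega .
\]
Test $\Div J=0$ with $\eta^2\log(1+r^{10}\omega)$, and use Proposition \ref{point} and $|E|\lesssim|z|^{-2}\omega$. This gives $\int_{A_r}|\nabla\omega|^2/\tilde\omega\lesssim r^{-2/3}\log r$. Since $\tilde\omega(\tilde v-v)=V-|z|^{-10}v$, it follows that
\begin{equation}\label{fisher}
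\int_{A_r}\tilde\omega\,|\tilde v-v|^2\lesssim r^{-2/3}\log r .
\end{equation}

\begin{lem}\label{whit}
After adding a constant to $\Phi$, we have $0\le x\Phi(x,0)\lesssim|x|^{1/3}$ for $|x|\ge R_0$, and
\[
\int_{A_r}\Phi^2\lesssim r^{1/3},\qquad\int_{A_r}\big(|v|^2+|\Phi|\big)\lesssim r\log r .
\]
For $K\ge1$ and $A_r^K=A_r\cap\{y>K\delta\}$,
\begin{equation}\label{tails}
\begin{aligned}
\int_{A_r^K}\big(|J|+\Phi^2\big)&\lesssim K^{-1}r^{1/3},&\qquad\int_{A_r^K}\omega&\lesssim K^{-1/2}r^{2/3},\\
\int_{A_r^K\cap\{\psi\le Cr^{1/3}\}}|v|^2&\lesssim K^{-1}r,&\int_{A_r^K}|v|^q&\lesssim K^{1-q/2}r^{(5-q)/3}\quad(2<q\le4).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
For a box $\Pi$ of size $L$, \eqref{box} and \eqref{p1} give
\[
\int_\Pi\omega\lesssim\sqrt L,\qquad\int_\Pi\omega|v|\lesssim1,\qquad\int_\Pi|v|^2\lesssim\sup_\Pi(\psi^\sharp)^2\lesssim L,\qquad\int_\Pi|v|^4\lesssim1 .
\]
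The first of these and \eqref{fisher} give $\int_\Pi|V|\lesssim1$. Hence $\int_\Pi|\nabla\Phi|=\int_\Pi|J|\lesssim1$. So the means of $\Phi$ over overlapping boxes of comparable size $L$ differ by $O(1/L)$. They converge as $L\to\infty$, and we normalize the limit to zero. Sobolev's inequality then gives $\int_\Pi\Phi^2\lesssim1$. Summing over boxes proves \eqref{tails}, and the first two bounds in the region $y>\delta$.

The circle in Lemma \ref{basic} can be chosen to contain a point where $|\Phi|\lesssim1/r$. The bound on the axis follows, since $\Phi(\cdot,0)$ is monotone. In the strip $y\le\delta$ we integrate $\Phi_y=-J_1$ from the axis and use Proposition \ref{point}.
\end{proof}

\begin{lem}\label{align}
Let $r^{-13/10}\le\beta_0\le r^{-1}$ and $M=\sqrt{2\max\{\Phi,\beta_0\}}$. Then
\begin{equation}\label{bog}
\int_{A_r\cap\{\Phi>\beta_0\}}\frac{\tilde\omega}M|\tilde v-Me_1|^2+\sqrt{\beta_0}\int_{A_r\cap\{\Phi\le\beta_0\}}\omega+\int_{r<|x|<2r}(v_1-M)^2\Big|_{y=0}\,dx\lesssim\log r .
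\end{equation}
\end{lem}

\begin{proof}
By \eqref{bern},
\[
-\Div(M\nabla\psi)+\partial_yM^2=\omega M+1_{\{\Phi>\beta_0\}}\Big(\frac{J\cdot v}M-2J_1\Big).
\]
On $\{\Phi>\beta_0\}$ the right side equals $\frac{\tilde\omega}M\big(|\tilde v-Me_1|^2+\tilde v\cdot(v-\tilde v)\big)-M|z|^{-10}$. This is at least
\[
\frac{\tilde\omega}{2M}|\tilde v-Me_1|^2-\frac{\tilde\omega}{2M}|v-\tilde v|^2-\tilde\omega|v-\tilde v|-M|z|^{-10}.
\]
By \eqref{fisher}, the last three terms have integral $O(\log r)$ over $A_r'$. Let $\eta$ be a cut-off function equal to $1$ on $A_r$ and $0$ outside $A_r'$. We multiply by $\eta$ and integrate. By Lemma \ref{whit}, the first two terms of \eqref{bog} are bounded by a constant times
\begin{equation}\label{ax}
\int_\R\eta\,(Mv_1-M^2)\,dx+O(\log r)=\frac12\int_\R\eta\,\big[v_1^2-M^2-(v_1-M)^2\big]\,dx+O(\log r),
\end{equation}
where the integrals are taken over the axis. On the other hand,
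\[
-\Phi_y=J_1=-\Div(\psi_y\nabla\psi)+\tfrac12\partial_y|v|^2+V_1 .
\]
Integrating this against $\eta$ gives $\int_\R\eta\,v_1^2\,dx=2\int_\R\eta\,\Phi\,dx+O(\log r)$. Since $2\Phi\le M^2$, inserting this in \eqref{ax} proves the lemma.
\end{proof}

The next lemma excludes that momentum is carried by a broad slow stream outside the jet.

\begin{lem}\label{tight}
For $0<\lambda\le1$,
\[
\int_{B_r}\min\{\Phi_+,\lambda r^{-2/3}\}\le C\lambda^{1/6}r+o(r)\qquad(r\to\infty).
\]
\end{lem}

\begin{proof}
It suffices to show, for $(r\log r)^{-1}\le b\le r^{-2/3}$, that
\begin{equation}\label{area}
b\,\big|B_r\cap\{\Phi>3b\}\big|\lesssim r\,(r^{2/3}b)^{1/6}+r^{99/100}.
\end{equation}
The lemma follows by summing over dyadic $b$. With large constants $C$, put
\[
r_b=b^{-4/5},\qquad\Xi=Cb^{-1}\log^2r,\qquad R=C(r+\Xi),\qquad c=CR^{1/9}b^{-1/3},
\]
and let $\cD=B_R\setminus\overline{B_{r_b}}$. By \eqref{p1}, $\psi<c$ on $S_{r_b}$.

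\emph{Good levels.} In $\cD$ the level curves of $\Phi$ are integral curves of $J$, and we orient them by $J$. We have $|J|-J_1\le\frac{\tilde\omega}{2M}|\tilde v-Me_1|^2$. Summing \eqref{bog} over dyadic annuli of radius $s$, with $\beta_0=s^{-5/4}\le b$, gives
\begin{equation}\label{def1}
\int_{\cD\cap\{\Phi>b\}}\big(|J|-J_1\big)\le\int_{\cD\cap\{\Phi>b\}}\frac{\tilde\omega}{2M}|\tilde v-Me_1|^2\lesssim\log^2r,\qquad M=\sqrt{2\Phi}.
\end{equation}
Also $J\cdot\nabla\psi=V\cdot\nabla\psi$. By \eqref{p2} and Lemma \ref{basic},
\[
\int_{\cD\cap\{c<\psi<2c\}}|J\cdot\nabla\psi|\lesssim c^{-5/2}(cR^{2/3})^{1/2}=c^{-2}R^{1/3}.
\]
By the coarea formula, there is a set of regular values $\beta\in(b,2b)$, of measure at least $b/2$, for which
\begin{equation}\label{good}
\int_{\cD\cap\{\Phi=\beta\}}(d\ell-dx)\le\Xi,\qquad\int_{\cD\cap\{\Phi=\beta\}\cap\{c<\psi<2c\}}|d\psi|<c .
\end{equation}
Fix such a $\beta$. We have $\Phi\le0$ on the negative axis. So almost every vertical line in $\{x<-r_b\}$ that meets $\cD\cap\{\Phi\ge\beta\}$ crosses the level set at a point where $dx<0$. By \eqref{good}, the set of abscissas of these lines has measure at most $\Xi/2$. In particular there is $x_*\in(-r_b-\Xi,-r_b)$ such that $\Phi<\beta$ on $\cD\cap\{x=x_*\}$.

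\emph{The curves of a good level.} Follow the level curve backward from a point of $\cD\cap B_{R/4}$. It does not come from the axis, because $J_2\le0$ there. It does not come from $S_R$ either. Such an arc would have length at least $3R/4$ and would advance by at most $R/4+r_b+\Xi$ in $x$, contrary to \eqref{good}. So the curve is closed, or it comes from $S_{r_b}$. In the second case we call the point \emph{principal}. By \eqref{good}, a principal point with $x\le r$ satisfies
\[
\psi\le2c,\qquad y<y_*:=r_b+\Xi+2\sqrt{r\,\Xi}.
\]
Inside a closed level curve in $\cD$ we have $\Phi<3b$. Indeed, \eqref{bern} gives
\[
\Delta\Phi-v\cdot\nabla\Phi=\omega^2+\curl E-E\cdot\nabla\psi ,
\]
so \eqref{stamp} and \eqref{p1} give $\Phi-\beta\lesssim Rr_b^{-5}+R^2r_b^{-16/3}=o(b)$.

Now let $z\in B_r\cap\cD$ with $\Phi(z)>3b$. Move vertically from $z$ to the height $\max\{y,y_*\}$, and then horizontally to $x=x_*$. This path lies in $\cD\cap B_{R/4}$ and crosses $\{\Phi=\beta\}$. No closed level curve in $\cD$ encloses either of its endpoints. So the path contains a principal point, which must lie on its vertical part. Thus $z$ lies below a principal point, and
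\[
\big|B_r\cap\{\Phi>3b\}\big|\le Cr_b^2+\int_{\cD\cap\{\Phi=\beta,\ \psi\le2c,\ y\le y_*\}}y\,d\ell .
\]

\emph{The area.} We integrate over the good levels and use the coarea formula. With $\mathcal S=\cD\cap\{b<\Phi<2b,\ \psi\le2c,\ y\le y_*\}$, the left side of \eqref{area} is at most $Cbr_b^2+C\int_{\mathcal S}y|J|$.

The function $\min\{G\omega_+,3c\}$ is superharmonic, and its Riesz measure dominates $\omega1_{\mathcal S}$. Evaluating it at $(0,2R)$ gives $\int_{\mathcal S}y\tilde\omega\lesssim cR$. We write $|J|\le\tilde\omega M+\tilde\omega|\tilde v-Me_1|$ and use \eqref{def1}:
\[
\int_{\mathcal S}y|J|\lesssim cR\sqrt b+\big(y_*\,cR\sqrt b\,\log^2r\big)^{1/2}.
\]
Up to powers of $\log r$ we have $br_b^2\le r^{3/5}$, $R\le r$, $c\le r^{4/9}$ and $y_*\sqrt b\le\sqrt r$. So the last term is at most $r^{35/36}$ up to logarithms. The term $cR\sqrt b$ is $O(r(r^{2/3}b)^{1/6})$ if $\Xi\le r$, and is at most $r^{17/18}$ up to logarithms otherwise. This proves \eqref{area}.
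\end{proof}

Since $(\Phi-b)_+\le\Phi^2/b$, Lemmas \ref{whit} and \ref{tight} imply
\begin{equation}\label{ui}
\int_{B_r}\Phi_+\lesssim r,\qquad\lim_{K\to\infty}\limsup_{r\to\infty}\frac1r\int_{A_r^K}\Phi_+=0 .
\end{equation}

\section{Conclusion of the proofs}\label{s:end}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to prove $F\ge0$, \eqref{asu} and \eqref{asw}. Let $r=r_n\to\infty$; we pass to subsequences freely. In the variables $X=x/r$ and $Y=y/\delta$, put
\[
\psi_n=r^{-1/3}\psi,\qquad U_n=\partial_Y\psi_n=r^{1/3}v_1,\qquad\omega_n=r\omega,\qquad\Phi_n=r^{2/3}\Phi,\qquad M_n=r^{1/3}M,
\]
where $M$ is defined with $\beta_0=r^{-5/4}$. Locally in $X\neq0$, Proposition \ref{point} shows that $U_n$ and $\omega_n$ are bounded, and that $\partial_Y\omega_n$ is bounded in $L^2$. By \eqref{grad} and its H\"older version, the profiles $\psi_n(X,\cdot)$ lie in a compact subset of $C^1_{\rm loc}[0,\infty)$.

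\emph{Step 1: the flow is locally parallel.} On $\{\Phi>\beta_0\}$ we have $\nabla M+\tilde\omega e_2=\frac{\tilde\omega}M(\tilde v-Me_1)^\perp$. Elsewhere $\nabla M=0$. So \eqref{bog}, \eqref{p2} and \eqref{fisher} give
\begin{equation}\label{dM}
\int_{A_r}|\nabla M+\omega e_2|=o(r^{2/3}),\qquad\int_{A_r\cap\{\Phi\le\beta_0\}}|J|=o(r^{1/3}).
\end{equation}
For fixed $X\ne0$, consider $r^{1/3}(v,M)(rX+\delta\xi,\delta Y)$ as a function of $(\xi,Y)$. By \eqref{dM}, \eqref{bog} and Fubini's theorem, for almost every $X$ each limit $(\bar v,\bar M)$ satisfies
\[
\nabla\bar M=-(\curl\bar v)\,e_2,\qquad\bar M=\bar v_1\ \text{ on }Y=0 .
\]
The field $\bar v-\bar Me_1$ is then divergence-free and curl-free, and it vanishes on the axis. Hence it is zero. So $\bar v=\bar M(Y)e_1$, where $\bar M$ is nonnegative and nonincreasing.

In the variables $(X,Y)$ it follows that $r^{1/3}v_2$, $U_n-M_n$ and $\omega_n+\partial_YM_n$ tend to zero in $L^1_{\rm loc}$. For almost every $X$, all limit profiles of $\psi_n(X,\cdot)$ are concave and nondecreasing. For $X<0$ they vanish, because $\Phi\le0$ on the negative axis. For $X>0$ we have $\Phi\ge0$ on the axis, so the second part of \eqref{dM} gives $\Phi_n-U_n^2/2\to0$ in $L^1_{\rm loc}$.

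\emph{Step 2: the profiles converge.} Let $h$ be smooth, with $h(0)=0$ and $h'$ of compact support. Let $\chi$ be a cut-off function equal to $1$ near $0$, and let $I\subset(0,\infty)$ be a compact interval. Put
\[
\cF_n(X)=r^{2/3}\int_0^\infty\chi(y/r)\,h(r^{-1/3}\psi)\,J_1(rX,y)\,dy .
\]
From $\Div J=0$, $J\cdot\nabla\psi=V\cdot\nabla\psi$ and \eqref{tails} we get
\begin{equation}\label{flux}
\cF_n'(X)=r^{4/3}\int_0^\infty\chi(y/r)\,h'(r^{-1/3}\psi)\,V\cdot\nabla\psi\,dy+o(1)\quad\text{in }L^1(I).
\end{equation}
By \eqref{p2} and \eqref{tails}, the integral is bounded in $L^1(I)$, and the part $Y>K$ contributes $O(K^{-1/2})$. So $\cF_n$ converges in $L^1(I)$ to some $\cF_h$.

We replace $\chi(y/r)$ by $\chi(Y/K)$ in $\cF_n$, at a cost $O(1/K)$ by \eqref{tails}. Then we use $J_1=-\Phi_y$ and Step 1:
\[
\limsup_{n\to\infty}\Big\|\cF_n-\frac12\int_0^\infty\partial_Y\big[\chi(Y/K)h(\psi_n)\big]U_n^2\,dY\Big\|_{L^1(I)}\lesssim\frac1K .
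\]
Let $(\nu_X)$ be a Young measure generated by the profiles. It is carried by concave nondecreasing functions $\bar\psi\lesssim\sqrt Y$. Letting $K\to\infty$, we find
\[
\frac12\int_0^\infty h'(\bar\psi)\,\bar\psi'^3\,dY=\cF_h(X)\qquad\text{for $\nu_X$-almost every }\bar\psi .
\]
For countably many $h$, these identities determine $\bar\psi'$ as a function of $\bar\psi$. Hence they determine $\bar\psi$, and $\nu_X$ is a Dirac mass.

Thus $\psi_n\to\Psi$ and $U_n\to U=\Psi_Y$ in measure, locally. The bound on $\partial_Y\omega_n$ gives $\omega_n\to\zeta=-U_Y$ in $L^2_{\rm loc}$, and $\zeta(X,\cdot)\in H^1(0,\infty)$ for almost every $X$.

\emph{Step 3: the limit is a Bickley jet.} We pass to von Mises variables. Define $\mathsf u(X,c)$ by $\mathsf u(X,\Psi(X,Y))=U(X,Y)$, and by $\mathsf u=0$ for $c\ge\sup_Y\Psi$. Extend it evenly in $c$, and put $\varphi=\mathsf u^2/2$. Then $\cF_h=\int_0^\infty h'\varphi\,dc$. Passing to the limit in \eqref{flux}, we obtain for $c>0$
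\[
\varphi_X=-\zeta_Y1_{\{\varphi>0\}},\qquad\varphi_c=-\zeta1_{\{\varphi>0\}} .
\]
In particular $\varphi\in H^1_{\rm loc}$. Let $\vartheta_\eps(\varphi)$ rise from $0$ to $1$ on $[\eps,2\eps]$. Multiply the first equation by $g(c)\vartheta_\eps(\varphi)/\mathsf u$, where $g\in C_0^\infty(\R)$. Since $dc=U\,dY$, the right side integrates to
\[
-\int g\,\vartheta_\eps\,\zeta_Y\,dY=\int g'\vartheta_\eps\,\zeta\,dc+\int g\,\zeta\,\partial_Y\vartheta_\eps\,dY .
\]
The last term is bounded by $C\sup\{\zeta:\eps\le\varphi\le2\eps\}$. It tends to zero with $\eps$, because $\zeta(X,\cdot)\in H^1$ vanishes at the end of the support of $U$, whether this end is finite or not. Hence
\begin{equation}\label{pme}
\mathsf u_X=\tfrac12(\mathsf u^2)_{cc}\quad\text{in distributions on }(0,\infty)\times\R .
\end{equation}

Proposition \ref{point} gives $\mathsf u\lesssim\min\{X^{-1/3},|c|^{-1}\}$. Lemma \ref{tight}, applied with radius $X_0r$, gives
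\[
\frac1{X_0}\int_0^{X_0}\int_0^\infty\min\{U^2/2,\lambda X_0^{-2/3}\}\,dY\,dX\lesssim\lambda^{1/6}.
\]
It follows that the mass $F'=\int_\R\mathsf u\,dc=2\int_0^\infty U^2\,dY$ is finite, and by \eqref{pme} it is constant. Taking $\lambda=CX_0^{2/3}c_1^{-2}$ shows that the mass in $\{|c|>c_1\}$ tends to zero in the mean as $X_0\to0$, for each $c_1>0$. The initial trace of $\mathsf u$ exists, since $\int\mathsf u^2\,dc\lesssim X^{-1/3}$ is integrable. It is therefore $F'$ times the Dirac mass at $0$.

By \textsc{Pierre}'s theorem \cite{Pierre}, a nonnegative solution of \eqref{pme} that is integrable on $(0,X_0)\times\R$ and bounded away from $X=0$ is determined by its initial trace, if this is a finite measure. So $\mathsf u$ is the Barenblatt solution
\[
\mathsf u=X^{-1/3}\big(6\alpha^2-\tfrac16c^2X^{-2/3}\big)_+,\qquad48\alpha^3=F' .
\]
Solving $\Psi_Y=\mathsf u(X,\Psi)$ gives $\Psi=6\alpha X^{1/3}\tanh(\alpha YX^{-2/3})$. That is, $Ue_1=U_{F'}$.

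\emph{Step 4: $F'=F$.} Let $s=\pm1$ and $x_0=sr$, and put $m=(r^2+\rho^2)^{-1}$. We test \eqref{bern} with the field $\mathbf a=m(\rho)(z-z_0)$. It is a gradient, it is tangent to the axis, and $\Div\mathbf a=2r^2m^2>0$. The term with $\nabla\omega$ drops out. The term with $E$ is $o(1/r)$, because $(\curl w)w_2=\frac12\partial_x(w_2^2-w_1^2)-\partial_y(w_1w_2)$ gives $\int E_2=0$. The force contributes $-sF/(4r)+O(r^{-2})$. By Lemma \ref{first} we may use \eqref{form}, in which $\omega_-$ contributes $O(r^{-2})$. Hence
\begin{equation}\label{mom}
r\iint k\,(\rho^2-\rho'^2)^2\,m(\rho)m(\rho')\,\omega_+\omega_+'\le r\int2r^2m^2\,\Phi_+-\frac{sF}4+o(1).
\end{equation}
Let $\mu(X)=(1+(X-s)^2)^{-1}$. By \eqref{ui} and the previous steps, the first term on the right tends to $\frac{F'}2\int_0^\infty\mu^2\,dX$.

On the left the integrand is nonnegative. We keep only the pairs with $X\in I$ and $|x-x'|,y,y'\le K\delta$, let $n\to\infty$, and then let $K\to\infty$ and $I\uparrow(0,\infty)$. For these pairs, $\rho^2-\rho'^2=2(x-x_0)(x-x')+O(K\delta|z-z'|)$. Moreover,
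\[
\int_\R(x-x')^2k\,dx'=\tfrac14\min\{y,y'\},\qquad\int_0^\infty\!\!\int_0^\infty\min\{Y,Y'\}\,\zeta\zeta'\,dY\,dY'=\int_0^\infty U^2\,dY=\frac{F'}2 .
\]
So the lower limit of the left side of \eqref{mom} is at least $\frac{F'}2\int_0^\infty(X-s)^2\mu^2\,dX$. Since
\[
\int_0^\infty\big((X-s)^2-1\big)\mu^2\,dX=-\frac s2 ,
\]
we obtain $sF'\ge sF$ for both signs $s$. Thus $F=F'\ge0$.

The limit does not depend on the subsequence. Convergence in measure, the bounds \eqref{decay} and the tail estimates \eqref{tails} give \eqref{asu} and \eqref{asw} for $v$. By \eqref{decayperp} they hold for $u(t)$, uniformly in $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $g=\curl f$. For large $R$ and $\sigma\ge0$ consider
\begin{equation}\label{app}
-\Delta\hat\omega+v\cdot\nabla\hat\omega=g\ \text{ in }B_R,\qquad\hat\omega=0\ \text{ on }\partial B_R,\qquad v=(\psi_y,-\psi_x),\quad\psi=G\omega,\quad\omega=\sigma\hat\omega ,
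\end{equation}
where $\hat\omega$ is extended by zero. For fixed $R$, \eqref{stamp} bounds $\hat\omega$ independently of $v$. By the Leray--Schauder theorem, for every $\sigma_1>0$ a continuum of solutions $(\sigma,\hat\omega)$ joins $\sigma=0$ to $\sigma=\sigma_1$. All solutions satisfy $\|\nabla\hat\omega\|_2\le\|f\|_2$.

Fix $R_0$ with $f=0$ outside $B_{R_0}$. Suppose that a solution has $\hat\omega\ge0$ on $S_{R_0}$. Then $\omega\ge0$ outside $B_{R_0}$. The proof of Lemma \ref{pos} applies without a cut-off function, since the boundary term on $S_R$ has the favorable sign. The right side of \eqref{posest} becomes $C\sigma(1+\Sigma)/r$. Hence $\int_{B_r}y\omega_+\lesssim(\sigma(1+\Sigma))^{1/2}r^{3/2}$. Summing over dyadic $r$ bounds $\Sigma$, and we get
\begin{equation}\label{apri}
\int_{B_r}y|\omega|\le C\sqrt\sigma\,r^{3/2}\qquad(r\ge2R_0),
\end{equation}
with $C$ independent of $R$ and of $\sigma\le\sigma_1$. In particular, $v=O(\sqrt\sigma)$ on compact sets.

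In case a., the maximum principle gives $\hat\omega\ge0$. In case b., we use the expansion
\[
Gg=\frac y{\pi|z|^2}\int f_1+O\big(y|z|^{-3}\big)
\]
to choose $R_0$ such that $Gg\ge2c_1y$ on $S_{R_0}$, with $c_1>0$. Consider solutions with $\hat\omega\ge0$ on $S_{R_0}$, and let $\sigma\to0$ and $R\to\infty$. By \eqref{apri} and elliptic estimates, $\hat\omega\to Gg$ in $C^1_{\rm loc}(\overline\HH)$. So there is $\sigma_0>0$ such that, for $\sigma\le\sigma_0$ and large $R$, the inequality $\hat\omega\ge0$ on $S_{R_0}$ implies $\hat\omega\ge c_1y$ on $S_{R_0}$. The inequality holds at $\sigma=0$ for large $R$. By connectedness it holds along the whole continuum over $[0,\sigma_0]$.

In both cases we have, for the given $\sigma$ and all large $R$, a solution of \eqref{app} with $\omega\ge0$ outside $B_{R_0}$. Testing with $\psi$ gives
\[
\int\omega^2=\sigma\int g\psi+\int_{S_R}\psi\,\partial_n\omega\,d\ell\le C .
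\]
Here we used that $\partial_n\omega\le0$ and $\psi\ge-C/R$ on $S_R$, and that $\int_{S_R}|\partial_n\omega|\,d\ell\le\sigma\|g\|_1$.

Let $R\to\infty$ and reflect across the axis. We obtain a smooth symmetric steady solution $v$ in $\R^2$ with force $\sigma f$. It satisfies $\nabla v\in L^2$ and \eqref{sign}, and $\psi=G\omega$ by \eqref{apri}. By \cite{KPR}, a steady solution with finite Dirichlet integral tends uniformly to a constant vector at infinity. By symmetry this vector is parallel to $e_1$. It is zero, because \eqref{apri} shows that the mean of $|\psi|$ over $B_r$ is $O(\sqrt r)$.
\end{proof}

\end{document}
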